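\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\diag}{\operatorname{diag}}

\title{Uniqueness of the injective III$_1$ factor without bicentralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the Connes--Haagerup theorem that the Araki--Woods factor $R_\infty$ is the only injective factor of type III$_1$ with separable predual. Triviality of the bicentralizer is neither assumed nor proved on the way. It is replaced by an elementary step, in which a row of approximate intertwiners is exchanged for its absolute value.
\end{abstract}

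\tableofcontents

\section{Introduction}

The classification of injective factors was completed by the following result.

\begin{theorem}[\cite{Connes85,Haagerup87}]\label{thm:main}
If $N$ is an injective factor of type {\rm III}$_1$ with separable predual, then $N\cong R_\infty$.
\end{theorem}

All the earlier proofs known to us have two halves. One half derives $N\cong R_\infty$ from the triviality of the bicentralizer. It is due to Connes \cite{Connes85}. Haagerup \cite{Haagerup16} gave a second proof, which Okayasu \cite{Okayasu} adapted to treat the different types in parallel. The other half shows that the bicentralizer is trivial. It is due to Haagerup \cite{Haagerup87}, was reproved by Marrakchi \cite{Marrakchi}, and has recently been extended to all III$_1$ factors by Houdayer and Marrakchi \cite{HM26}; see also \cite{OpenAI,Zhou}.

The argument below replaces both halves. Apart from textbook material, it quotes four results, all from before 1980:
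\begin{itemize}
\item Takesaki's structure theorem for the continuous core;
\item the Connes--Takesaki relative commutant theorem;
\item Connes' theorem that injective II$_1$ factors are hyperfinite;
\item the Araki--Woods classification.
\end{itemize}
They are stated in \S\ref{sec:prelim}, and each is already used in \cite{Haagerup16} or in \cite{Haagerup87}, on which \cite{Haagerup16} depends. We do not need bicentralizers, Connes--St\o rmer transitivity, $\mathbb{Q}$-stable states, the Connes--Woods criterion, or the classification of automorphisms.

Let $H$ be the standard Hilbert space of $N$, let $\xi$ be the vector of a faithful normal state, and let $\zeta$ be a finite tuple of self-adjoint vectors in $H$. The proof has four steps.

\medskip\noindent\underline{\textbf{Step 1}} (\S\ref{sec:criterion})\\
Suppose that two tuples $\zeta_1,\zeta_2$ are almost intertwined with a common third tuple by families $(a_{1i})$, $(a_{2i})$ with $\sum_i a_{\nu i}^*a_{\nu i}=1$. Suppose also that the two families produce almost the same positive functional. We show that $\zeta_1$ and $\zeta_2$ are then almost unitarily equivalent.

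Nothing is assumed about $\sum_i a_{\nu i}a_{\nu i}^*$. This is the main point, because controlling such a sum is the purpose of the bicentralizer in \cite{Haagerup16}. We put all the $a_{\nu i}$ in one row $Z$ and pass to the entries of $|Z|$. They form a family closed under adjoints, so for them the two sums coincide.

\medskip\noindent\underline{\textbf{Step 2}} (\S\ref{sec:split})\\
A corner of the core of $N$ is an irreducible hyperfinite II$_1$ subfactor $R$ of $N\,\overline\otimes\,B(L^2[0,\alpha])$. For large $\alpha$, the tuple $\zeta$ is approximately represented by a tuple $z$ in a matrix subfactor $F$ of $R$. A tuple of product vectors $\xi\otimes y$, with $y$ a tuple of scalar matrices, is approximately represented by the same $z$.

\medskip\noindent\underline{\textbf{Step 3}} (\S\ref{sec:split})\\
The two functionals obtained in Step 2 almost agree on $F$. After averaging over unitaries of $F'\cap R$ they almost agree everywhere. By Step 1, $\zeta$ is almost unitarily equivalent to $\xi\otimes y$.

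\medskip\noindent\underline{\textbf{Step 4}} (\S\ref{sec:main})\\
Iterating Step 3 exhibits $N$ as an infinite tensor product of matrix algebras.

\medskip
Several ideas are Haagerup's. The corner of the core, the Fej\'er kernel and the plan of reducing to the Araki--Woods theorem come from \cite{Haagerup16}, which is the closest earlier work. Averaging over the centralizer of a dominant weight, together with the relative commutant theorem, comes from \cite{Haagerup87}. The use of random sums and a limiting finite algebra in \S\ref{sec:criterion} is a variant of his treatment of $\delta$-related tuples \cite{Haagerup85,Haagerup89}; compare also \cite[\S2]{Marrakchi}. Theorem \ref{thm:split} is a version of the product property of Connes and Woods \cite{ConnesWoods}, and Step 4 is the usual kind of iteration of such a property. The estimate for $|Z|$ is a bimodule form of the Araki--Yamagami inequality \cite{ArakiYamagami}. In quantum information theory, passing from $Z$ to $|Z|$ corresponds to composing a channel with its Petz recovery map \cite{Petz,BarnumKnill}. What we believe to be new is the one-sided criterion, Theorem \ref{thm:criterion}, and its direct application inside the core.

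\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $N$ is a type III factor with separable predual, in standard form on $H$ with conjugation $J$. We write $\eta x=Jx^*J\eta$ and $\eta^*=J\eta$ for $x\in N$, $\eta\in H$. Fix a faithful normal state $\varphi$, with vector $\xi=\xi^*$ in the natural cone, modular operator $\Delta$ and modular group $\sigma$. Thus $\xi x=\Delta^{1/2}x\xi$ for $x\in N$.

For nonzero separable Hilbert spaces $K,K'$ put
\[
N(K,K')=N\,\overline\otimes\,B(K,K'),\qquad H(K,K')=H\otimes\HS(K,K'),
\]
where $\HS$ denotes the Hilbert--Schmidt operators. When $K=K'$ we write $N(K)$ and $H(K)$. The space $H(K)$ carries the standard form of $N(K)$, and the rectangular spaces are corners of $N(K\oplus K')$ and $H(K\oplus K')$. Their elements are matrices over $N$ and $H$, with the usual rules
\[
(x\otimes a)(\eta\otimes b)(x'\otimes a')=x\eta x'\otimes aba',\qquad(\eta\otimes b)^*=\eta^*\otimes b^*.
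\]
In particular $H(\C,K)=H\otimes K$. An element $u\in N(K,K')$ is \emph{unitary} if $u^*u=1$ and $uu^*=1$. A vector $\eta\in H(K)$ is \emph{self-adjoint} if $\eta^*=\eta$.

A $d$-tuple of vectors is treated as a single vector in the Hilbert direct sum, and all operations on tuples are componentwise. We put $[a,\eta]=a\eta-\eta a$ and $\omega_\eta(a)=\langle a\eta,\eta\rangle$. Note that
\begin{equation}\label{eq:omega}
\|\omega_\eta-\omega_{\eta'}\|\le(\|\eta\|+\|\eta'\|)\,\|\eta-\eta'\|.
\end{equation}

\subsection{Two standard facts}

\begin{lemma}\label{lem:lip}
If $a\in N(K)$ is self-adjoint, $\eta\in H(K)^d$, and $\phi\colon\R\to\R$ is $1$-Lipschitz, then $\|[\phi(a),\eta]\|\le\|[a,\eta]\|$.
\end{lemma}

\begin{proof}
Left and right multiplication by $a$ are commuting self-adjoint operators $X,Y$. By joint functional calculus, $(\phi(X)-\phi(Y))^2\le(X-Y)^2$.
\end{proof}

\begin{lemma}\label{lem:dense}
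The unitaries are weakly dense in the unit ball of $N(K,K')$.
\end{lemma}

\begin{proof}
Nonzero projections in a $\sigma$-finite type III factor are equivalent, so each of these spaces contains a unitary, and we may assume $K=K'=\ell^2$. Let $w_n$ be the upper left $n\times n$ corner of a contraction $w$. The unitaries
\[
\begin{pmatrix}w_n&(1-w_nw_n^*)^{1/2}\\(1-w_n^*w_n)^{1/2}&-w_n^*\end{pmatrix}\oplus1
\]
converge weakly to $w$.
\end{proof}

\subsection{The continuous core}

Let $P$ be multiplication by the variable $s$ on $L^2(\R)$ and on $H\otimes L^2(\R)$. For a bounded interval $I$ of positive length put $q_I=1_I(P)$. Using the Fourier transform $\hat\eta(r)=(2\pi)^{-1/2}\int e^{-irs}\eta(s)\,ds$, define $\pi(x)$ for $x\in N$ by
\[
(\pi(x)\eta)^\wedge(r)=\sigma_{-r}(x)\hat\eta(r),\qquad\eta\in H\otimes L^2(\R).
\]
The core $C=N\rtimes_\sigma\R$ is the von Neumann subalgebra of $N(L^2(\R))$ generated by $\pi(N)$ and the unitaries $e^{itP}$. One checks on the generators that
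\begin{equation}\label{eq:cov}
e^{itP}\pi(x)e^{-itP}=\pi(\sigma_t(x)),\qquad\Delta^{it}\otimes e^{-itP}\in C'\qquad(t\in\R).
\end{equation}

\begin{theorem}\label{thm:core}
Let $N$ be of type {\rm III}$_1$.
\begin{itemize}
\item[\rm(a)] {\rm\cite{Takesaki73}} $C$ is a {\rm II}$_\infty$ factor. Its trace $\tau$, suitably normalized, is given on $q_ICq_I$ by the vector $\xi\otimes e^{-P/2}1_I$. In particular $\tau(q_I)=\int_Ie^{-s}\,ds$.
\item[\rm(b)] {\rm\cite[Chapter II, Theorem 5.1]{ConnesTakesaki}} $C'\cap N(L^2(\R))=\C1$.
\item[\rm(c)] {\rm\cite{Connes76}} If $N$ is injective, then so is the {\rm II}$_1$ factor $q_ICq_I$, which is therefore generated by an increasing sequence of unital matrix subfactors.
\end{itemize}
\end{theorem}

To match these with the usual formulations, recall that the GNS map of the dual weight $\tilde\varphi$ sends $g(P)$ to $(2\pi)^{-1/2}\xi\otimes g$ for $g\in L^2\cap L^\infty$. The trace in (a) is $\tau=2\pi\tilde\varphi(e^{-P}\,\cdot\,)$. For (b), $C$ is the centralizer of the dominant weight $\varphi\otimes\Tr(e^{-P}\,\cdot\,)$, and the cited theorem says that the relative commutant of this centralizer is its center.

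\subsection{Infinite tensor products}

Let $y_n$ be an invertible matrix of norm one in $S_n=\HS(\C^{m_n})$, $n\ge1$. The algebras $M_{m_n}(\C)$ act on $\bigotimes_n(S_n,y_n)$ from the left and from the right. The left actions generate the factor $\bigotimes_n(M_{m_n}(\C),\omega_{y_n})$, and the right actions generate its commutant \cite[\S XIV.1]{TakesakiIII}.

\begin{theorem}[{\cite[Theorem 7.6]{ArakiWoods}, with \cite{Connes73}}]\label{thm:AW}
If such an infinite tensor product is of type {\rm III}$_1$, it is isomorphic to $R_\infty$.
\end{theorem}

\section{Almost unitary equivalence from one-sided intertwiners}\label{sec:criterion}

This section proves the following criterion. Injectivity plays no role in it, and no bound on $\|\eta\|$ is required.

\begin{theorem}\label{thm:criterion}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for all $d,n,K_1,K_2,K$. Let $\zeta_\nu\in H(K_\nu)^d$ $(\nu=1,2)$ and $\eta\in H(K)^d$ be self-adjoint, with $\|\zeta_\nu\|\le1$. Suppose that $a_{\nu1},\dots,a_{\nu n}\in N(K_\nu,K)$ satisfy
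\begin{itemize}
\item[\rm(a)] $\sum_ia_{\nu i}^*a_{\nu i}=1$ for $\nu=1,2$,
\item[\rm(b)] $\sum_i\|a_{\nu i}\zeta_\nu-\eta a_{\nu i}\|^2<\delta$ for $\nu=1,2$,
\item[\rm(c)] $\big\|\sum_i\omega_{a_{1i}\zeta_1}-\sum_i\omega_{a_{2i}\zeta_2}\big\|<\delta$ in $N(K)_*$.
\end{itemize}
Then there is a unitary $u\in N(K_1,K_2)$ with $\|u\zeta_1-\zeta_2u\|<\varepsilon$.
\end{theorem}

Given such data, put $K_0=K_1\oplus K_2$ and $L=N(K_0)$, and let $p_1,p_2\in L$ be the coordinate projections. Regard $\zeta_1,\zeta_2$ as diagonal blocks in $H(K_0)^d$, and set
\[
\zeta=\zeta_1+\zeta_2,\qquad\rho(y)=\omega_{\zeta_1}(y)-\omega_{\zeta_2}(y)=\langle y\zeta,(p_1-p_2)\zeta\rangle\quad(y\in L).
\]
Then $\zeta$ is self-adjoint, commutes with $p_1$ and $p_2$, and has norm at most $2$. The first lemma makes the intertwiners self-adjoint.

\begin{lemma}\label{lem:gram}
If {\rm(a)--(c)} hold, there are finitely many self-adjoint $b_j\in L$ with
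\[
\sum_jb_j^2=1,\qquad\sum_j\|[b_j,\zeta]\|^2\le4\delta,\qquad\Big|\rho\Big(\sum_jb_jyb_j\Big)\Big|\le\delta\|y\|\quad(y\in L).
\]
\end{lemma}

\begin{proof}
Extend the $a_{\nu i}$ by zero to elements of $N(K_0,K)$ and list them as $a_1,\dots,a_{2n}$. Form the row $Z=(a_1,\dots,a_{2n})$ and its polar decomposition $Z=wB$, where $B=|Z|=(B_{ij})\in M_{2n}(L)$. Summing the diagonal entries of $B^*B=Z^*Z$ gives
\[
\sum_{i,j}B_{ij}^*B_{ij}=\sum_ja_j^*a_j=p_1+p_2=1.
\]

Apply Lemma \ref{lem:lip} with $\phi(t)=|t|$ to the operator $\left(\begin{smallmatrix}0&Z^*\\Z&0\end{smallmatrix}\right)$, whose absolute value is $B\oplus|Z^*|$, and to the self-adjoint vector $\diag(\zeta,\dots,\zeta,\eta)$. The commutator of this operator with this vector has two off-diagonal blocks, which are adjoint to each other up to sign. Hence, by (b),
\[
\sum_{i,j}\|[B_{ij},\zeta]\|^2\le2\sum_j\|a_j\zeta-\eta a_j\|^2\le4\delta.
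\]

For $y\in L$ put $\tilde y=w\diag(y,\dots,y)w^*\in N(K)$. Since $B=w^*Z$, we have $B^*\diag(y,\dots,y)B=Z^*\tilde yZ$. Summing diagonal entries again,
\[
\rho\Big(\sum_{i,j}B_{ij}^*yB_{ij}\Big)=\rho\Big(\sum_ja_j^*\tilde ya_j\Big)=\sum_i\omega_{a_{1i}\zeta_1}(\tilde y)-\sum_i\omega_{a_{2i}\zeta_2}(\tilde y).
\]
By (c), this has modulus at most $\delta\|\tilde y\|\le\delta\|y\|$.

Finally, let the $b_j$ be the real and imaginary parts of all the $B_{ij}$. Because $B_{ij}^*=B_{ji}$, this replacement changes neither $\sum B_{ij}^*yB_{ij}$ nor, by the parallelogram law, $\sum\|[B_{ij},\zeta]\|^2$.
\end{proof}

There is no bound on the number of the $b_j$. The second lemma tests them against a given $y$ by means of a single bounded operator.

\begin{lemma}\label{lem:random}
Let $b_j\in L$ be finitely many self-adjoint operators with $\sum_jb_j^2=1$ and $\sum_j\|[b_j,\zeta]\|^2\le\gamma^2$, where $\gamma>0$. For every contraction $y\in L$ and every $c>0$ there is $a\in L$ with $\|a\|\le c$ such that
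\[
\|[a,\zeta]\|^2\le\gamma(16c^2+\gamma),\qquad\Big(\sum_j\|[y,b_j]\zeta\|^2\Big)^{1/2}\le\|[y,a]\zeta\|+\gamma^{1/2}+\frac7c.
\]
\end{lemma}

\begin{proof}
Let $A=\sum_j\theta_jb_j$, where the $\theta_j$ are independent uniform signs. Then $A^2=1+\sum_{i<j}\theta_i\theta_j(b_ib_j+b_jb_i)$. Using $(x+x^*)^2\le2(x^*x+xx^*)$, we get
\[
\E A^4=1+\sum_{i<j}(b_ib_j+b_jb_i)^2\le1+2\sum_{i,j}b_ib_j^2b_i=3.
\]
Put $A_c=\phi(A)$, where $\phi(t)=\max(-c,\min(t,c))$. Since $|t-\phi(t)|\le t^2/c$, we have $\E(A-A_c)^2\le3/c^2$. Apply this to the vectors $\zeta$ and $y\zeta$, of norm at most $2$. As $4\sqrt3<7$, it gives
\begin{equation}\label{eq:trunc}
\Big(\sum_j\|[y,b_j]\zeta\|^2\Big)^{1/2}=\big(\E\|[y,A]\zeta\|^2\big)^{1/2}\le\big(\E\|[y,A_c]\zeta\|^2\big)^{1/2}+\frac7c.
\end{equation}
By Lemma \ref{lem:lip}, $\E\|[A_c,\zeta]\|^2\le\E\|[A,\zeta]\|^2\le\gamma^2$. So some value $a$ of $A_c$ satisfies
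\[
\|[y,a]\zeta\|^2-\gamma^{-1}\|[a,\zeta]\|^2\ge\E\|[y,A_c]\zeta\|^2-\gamma.
\]
This yields the first assertion because $\|[y,a]\zeta\|\le4c$, and the second by \eqref{eq:trunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose the theorem fails for some $\varepsilon$. For each $k\ge1$ take a counterexample with $\delta=1/k$, and denote the associated objects by $L^{(k)},\zeta^{(k)},\rho^{(k)}$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $\mathcal A$ consist of the bounded sequences $y=(y_k)$, $y_k\in L^{(k)}$, with $\lim_{\mathcal U}\|[y_k,\zeta^{(k)}]\|=0$. Since the $\zeta^{(k)}$ are self-adjoint, $\mathcal A$ is a unital C$^*$-algebra. It contains the sequences $p_1,p_2$. The positive functional
\[
\chi(y)=\lim_{\mathcal U}\omega_{\zeta^{(k)}}(y_k)
\]
is a trace on $\mathcal A$, because $\|y_k^*\zeta^{(k)}\|=\|\zeta^{(k)}y_k\|$ has the same limit as $\|y_k\zeta^{(k)}\|$. Let $Q$ be the von Neumann algebra generated by $\mathcal A$ in the GNS representation. Then $\chi$ extends to a faithful normal finite trace on $Q$, whose $2$-norm we denote by $\|\cdot\|_2$.

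We claim that $p_1$ and $p_2$ are equivalent in $Q$. By the comparison theorem, it suffices to show that $\chi((p_1-p_2)z)=0$ for each central contraction $z\in Q$. Let $c>0$. Kaplansky's density theorem gives a contraction $y=(y_k)\in\mathcal A$ with $\|y-z\|_2\le c^{-2}$. For each $k$ take operators $b_j$ as in Lemma \ref{lem:gram}. Since $\sum_jb_jy_kb_j-y_k=\sum_jb_j[y_k,b_j]$, the Cauchy--Schwarz inequality gives
\[
|\rho^{(k)}(y_k)|\le\frac1k+2\Big(\sum_j\|[y_k,b_j]\zeta^{(k)}\|^2\Big)^{1/2}.
\]
Apply Lemma \ref{lem:random} for each $k$, with $\gamma=2k^{-1/2}$. The resulting operators form an element $a\in\mathcal A$ with $\|a\|\le c$ and
\[
|\chi((p_1-p_2)y)|=\lim_{\mathcal U}|\rho^{(k)}(y_k)|\le2\|[y,a]\|_2+\frac{14}c.
\]
As $z$ is central, $\|[y,a]\|_2=\|[y-z,a]\|_2\le2/c$. Thus $|\chi((p_1-p_2)z)|\le18/c+2/c^2$, and letting $c\to\infty$ proves the claim.

Use Kaplansky's theorem to approximate a partial isometry from $p_1$ to $p_2$ by a contraction in $p_2\mathcal Ap_1$, and evaluate at a suitable index $k$. For the $k$-th counterexample we obtain a contraction $w\in N(K_1,K_2)$ with
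\[
\|w\zeta_1-\zeta_2w\|<\frac\varepsilon3,\qquad\|\zeta_1\|^2-\|w\zeta_1\|^2<\frac{\varepsilon^2}9,\qquad\|\zeta_2\|^2-\|\zeta_2w\|^2<\frac{\varepsilon^2}9.
\]
By Lemma \ref{lem:dense} there are unitaries $u$ tending weakly to $w$. For them,
\[
\|(u-w)\zeta_1\|^2\to\|\zeta_1\|^2-\|w\zeta_1\|^2,\qquad\|\zeta_2(u-w)\|^2\to\|\zeta_2\|^2-\|\zeta_2w\|^2.
\]
So $\|u\zeta_1-\zeta_2u\|<\varepsilon$ for some unitary $u$, a contradiction.
\end{proof}

\section{Splitting a matrix algebra off an injective III$_1$ factor}\label{sec:split}

From now on $N$ is injective and of type III$_1$. We show that finitely many vectors can be brought close to product form simultaneously.

\begin{theorem}\label{thm:split}
For every $\zeta\in H^d$ and $\varepsilon>0$ there are $m\in\mathbb N$, a unitary $u\in N(\C,\C^m)$ and $y\in M_m(\C)^d$ such that $\|u\zeta u^*-\xi\otimes y\|<\varepsilon$.
\end{theorem}

For $\alpha>0$ we use the notation
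\begin{gather*}
K=L^2[0,\alpha],\qquad q=q_{[0,\alpha]},\qquad R=qCq\subset M=N(K),\\
f=\alpha^{-1/2}1_{[0,\alpha]}\in K,\qquad\Omega=\xi\otimes e^{-P/2}f.
\end{gather*}
By Theorem \ref{thm:core}, $\omega_\Omega$ is a trace on $R$, and $R$ is generated by unital matrix subfactors $F_1\subset F_2\subset\cdots$. Since $q\in C$, we also have
\[
R'\cap M=\big(C'\cap N(L^2(\R))\big)q=\C q.
\]
For $g\in L^2(\R)$, let $V_g\in N(\C,L^2(\R))$ be the operator $\eta\mapsto\eta\otimes g$.

We need three lemmas. The first represents vectors of $H$ by elements of $R$.

\begin{lemma}\label{lem:fejer}
Let $\zeta=x\xi$ be self-adjoint, where $x\in N^d$ is entire for $\sigma$. Then $z=q\pi(x)e^{P/2}q\in R^d$ is self-adjoint, $\|z\Omega\|\le\|\zeta\|$, and $\|z\Omega-V_f\zeta\|\to0$ as $\alpha\to\infty$.
\end{lemma}

\begin{proof}
From $x\xi=\xi x^*=\sigma_{-i/2}(x^*)\xi$ we get $x=\sigma_{-i/2}(x^*)$. By \eqref{eq:cov},
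\[
qe^{itP}\pi(x^*)q=q\pi(\sigma_t(x^*))e^{itP}q.
\]
Both sides are entire in $t$, and $t=-i/2$ gives $z^*=z$.

Next, $z\Omega=q\pi(x)(\xi\otimes f)$, and the Fourier transform of $\pi(x)(\xi\otimes f)$ is $r\mapsto\hat f(r)\Delta^{-ir}\zeta$. Hence $\|z\Omega\|\le\|\zeta\|$. Since $q$ fixes $V_f\zeta$,
\[
\|z\Omega-V_f\zeta\|^2\le\int_\R\|\Delta^{-ir}\zeta-\zeta\|^2\,|\hat f(r)|^2\,dr.
\]
This tends to $0$, because $|\hat f(r)|^2=(1-\cos\alpha r)/(\pi\alpha r^2)$ is the Fej\'er kernel.
\end{proof}

Formally, $\xi\otimes e^{-P/2}$ is the square root of the dominant weight, and so commutes with $C$. It is not a vector, but the following approximation is all we need.

\begin{lemma}\label{lem:Xi}
For each $\alpha$ there is a sequence of self-adjoint vectors $\Xi_j\in H(K)$ such that
\[
\lim_{j\to\infty}\Xi_j\,cV_g=c(\xi\otimes e^{-P/2}g)
\]
in norm, for all $c\in qC$ and all compactly supported $g\in L^2(\R)$.
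\end{lemma}

\begin{proof}
Choose self-adjoint finite rank operators $D_j$ on $K$ converging strongly to $e^{-P/2}|_K$, and put $\Xi_j=\xi\otimes D_j$. Let $a=cV_g\in N(\C,K)$. By \eqref{eq:cov}, the vector $a\xi=c(\xi\otimes g)$ lies in the domain of $\Delta^{1/2}\otimes e^{-P/2}$, and its image is $c(\xi\otimes e^{-P/2}g)$. Since $a\xi\in H\otimes K$ and $P$ is bounded on $K$, it also lies in the domain of $\Delta^{1/2}\otimes1$. Applying $\xi x=\Delta^{1/2}x\xi$ to the entries of the column $a$, we obtain
\[
\Xi_ja=(1\otimes D_j)(\Delta^{1/2}\otimes1)a\xi\longrightarrow(\Delta^{1/2}\otimes e^{-P/2})a\xi.\qedhere
\]
\end{proof}

The third lemma is a familiar reverse martingale argument. It is the only place where $R'\cap M=\C q$ is used.

\begin{lemma}\label{lem:average}
Let $F$ be one of the $F_k$, and let $\psi\in M_*$ satisfy $\|\psi|_F\|<\delta$. Then there are unitaries $u_1,\dots,u_n\in F'\cap R$ with $\|\frac1n\sum_i\psi(u_i^*\,\cdot\,u_i)\|<\delta$.
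\end{lemma}

\begin{proof}
For $F_k\supset F$ put $M_k=(F'\cap F_k)'\cap M$. In the decomposition $M=F\otimes(F'\cap M)$ we have $M_k=F\otimes(F_k'\cap M)$, so the $M_k$ decrease to $F\otimes(R'\cap M)=F$. It follows that $\|\psi|_{M_k}\|<\delta$ for some $k$. Otherwise there would be contractions $y_k\in M_k$ with $|\psi(y_k)|\ge\delta$, and a weak cluster point would be a contraction $y\in F$ with $|\psi(y)|\ge\delta$.

For this $k$, let $u_1,\dots,u_n$ be the signed permutation matrices in the matrix algebra $F'\cap F_k$. They form a group spanning that algebra, so $y\mapsto\frac1n\sum_iu_i^*yu_i$ maps $M$ contractively into $M_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The vectors $x\xi$ with $x$ entire form a dense $J$-invariant subspace of $H$. After approximating, passing to real and imaginary parts, and rescaling, we may assume that $\zeta$ is as in Lemma \ref{lem:fejer} and that $\|\zeta\|\le1$. Let $\delta\in(0,1)$ correspond to $\varepsilon$ in Theorem \ref{thm:criterion}.

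\medskip\noindent\emph{The first tuple.}
Put $K_1=\C$, $\zeta_1=\zeta$ and $W_1=V_f$. By Lemma \ref{lem:fejer} we can fix $\alpha$ and a self-adjoint $z\in R^d$ with
\begin{equation}\label{eq:W1}
\|z\Omega\|\le1,\qquad\|W_1\zeta_1-z\Omega\|<\delta/2.
\end{equation}
Since $\omega_\Omega$ is a trace on $R$, these properties survive when $z$ is replaced by its trace-preserving conditional expectation onto $F=F_k$, for large $k$. So we assume $z\in F^d$.

\medskip\noindent\emph{The second tuple.}
Let $(e_{il})_{i,l=1}^m$ be matrix units of $F$, and let $\underline b\in M_m(\C)$ denote the matrix of $b\in F$. With $\kappa=m^{-1/2}\|\Omega\|$ we have $\omega_\Omega(b)=\kappa^2\Tr(\underline b)$ for $b\in F$. Put $K_2=\C^m$ and $\zeta_2=\xi\otimes\kappa\underline z$. This tuple is self-adjoint, and
\begin{equation}\label{eq:onF}
\omega_{\zeta_2}(1\otimes\underline b)=\omega_{z\Omega}(b)\qquad(b\in F).
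\end{equation}
In particular $\|\zeta_2\|\le1$.

Choose an interval $I$ around $-2\log\kappa$, so short that $|e^{-s/2}-\kappa|\le\kappa\delta/2$ on $I$ and $\tau(q_I)\le\tau(e_{11})$. Since $C$ is a factor, there is $v\in C$ with $v^*v=q_I$ and $vv^*\le e_{11}$. Take a unit vector $g\in L^2(I)$ and define the rows
\[
W_2=\big(e_{l1}vV_g\big)_{l=1}^m\in N(\C^m,K),\qquad\Omega_2=\big(e_{l1}v(\xi\otimes e^{-P/2}g)\big)_{l=1}^m\in H(\C^m,K).
\]
The matrix unit relations give
\begin{equation}\label{eq:W2F}
W_2^*W_2=1,\qquad bW_2=W_2(1\otimes\underline b)\quad(b\in F).
\end{equation}
Hence $W_2\zeta_2-z\Omega_2$ is the row with entries $ze_{l1}v(\xi\otimes h)$, where $h=(\kappa-e^{-P/2})g\in L^2(I)$. Therefore
\begin{equation}\label{eq:W2}
\|W_2\zeta_2-z\Omega_2\|=\|\underline z\|_{\HS}\,\|h\|=\kappa^{-1}\|\zeta_2\|\,\|h\|\le\delta/2.
\end{equation}

\medskip\noindent\emph{The intertwiners.}
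Let $\psi=\omega_{W_1\zeta_1}-\omega_{W_2\zeta_2}\in M_*$. By \eqref{eq:onF} and \eqref{eq:W2F}, $\omega_{W_2\zeta_2}$ agrees with $\omega_{z\Omega}$ on $F$. So $\|\psi|_F\|<\delta$ by \eqref{eq:omega} and \eqref{eq:W1}. Take $u_1,\dots,u_n\in F'\cap R$ from Lemma \ref{lem:average} and set
\[
a_{\nu i}=n^{-1/2}u_iW_\nu.
\]
These operators satisfy conditions (a) and (c) of Theorem \ref{thm:criterion}.

For (b), write $\Omega_1=\Omega$. Lemma \ref{lem:Xi}, applied to each column, shows that $\Xi_j\,cW_\nu\to c\,\Omega_\nu$ for all $c\in R$ and $\nu=1,2$. The tuples
\[
\eta_j=\tfrac12(z\Xi_j+\Xi_jz)\in H(K)^d
\]
are self-adjoint. Taking $c=u_i$, and then $c$ equal to the components of $zu_i$, we find $\eta_ju_iW_\nu\to zu_i\Omega_\nu=u_iz\Omega_\nu$. By \eqref{eq:W1} and \eqref{eq:W2},
\[
\lim_{j\to\infty}\sum_i\|a_{\nu i}\zeta_\nu-\eta_ja_{\nu i}\|^2=\|W_\nu\zeta_\nu-z\Omega_\nu\|^2\le\delta^2/4<\delta.
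\]
So (b) holds with $\eta=\eta_j$ for large $j$.

Theorem \ref{thm:criterion} now gives a unitary $u\in N(\C,\C^m)$ with $\|u\zeta-\zeta_2u\|<\varepsilon$. This is the assertion, with $y=\kappa\underline z$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

It remains to iterate Theorem \ref{thm:split}. Here we write the matrix factor on the left. A unitary $u\in N(\C,\C^m)$ induces an isomorphism $x\mapsto uxu^*$ of $N$ onto $M_m(\C)\otimes N$. It also induces a unitary $\eta\mapsto u\eta u^*$ of $H$ onto $\HS(\C^m)\otimes H$, which respects the left and right actions. We call a unitary of the latter form a \emph{splitting}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\eta_k)$ be a dense sequence in $H$. We construct splittings $U_n\colon H\to S_n\otimes H$, with $S_n=\HS(\C^{m_n})$, and invertible matrices $y_n$ of norm one in $S_n$. Put $S^{(n)}=S_1\otimes\dots\otimes S_n$, $\Theta_0=1$ and
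\[
\Theta_n=(1\otimes U_n)\Theta_{n-1}\colon H\to S^{(n)}\otimes H.
\]
We require that
\begin{equation}\label{eq:induct}
\|U_n\xi-y_n\otimes\xi\|<2^{-n},\qquad\operatorname{dist}\big(\Theta_n\eta_k,\,S^{(n)}\otimes\xi\big)<2^{-n}\quad(k\le n).
\end{equation}
To obtain $U_n$ and $y_n$, apply Theorem \ref{thm:split} with small $\varepsilon$ to the tuple consisting of $\xi$ and the $H$-valued coordinates of $\Theta_{n-1}\eta_1,\dots,\Theta_{n-1}\eta_n$ in an orthonormal basis of $S^{(n-1)}$. A small perturbation makes the matrix corresponding to $\xi$ invertible and of norm one.

Define isometries $T_n\colon S^{(n)}\to H$ by $T_n\beta=\Theta_n^{-1}(\beta\otimes\xi)$. Regard the $S^{(n)}$ as increasing subspaces of $S=\bigotimes_n(S_n,y_n)$. By the first inequality in \eqref{eq:induct},
\[
\|T_{n+1}(\beta\otimes y_{n+1})-T_n\beta\|\le2^{-n-1}\|\beta\|\qquad(\beta\in S^{(n)}).
\]
So the $T_n$ converge on $\bigcup_nS^{(n)}$, and the limit extends to an isometry $T\colon S\to H$ with $\|T|_{S^{(n)}}-T_n\|\le2^{-n}$. By the second inequality in \eqref{eq:induct}, the distance from $\eta_k$ to the range of $T$ is at most $2^{-n}(1+\|\eta_k\|)$ for every $n\ge k$. Hence $T$ is unitary.

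Let $b\in M_{m_1}(\C)\otimes\dots\otimes M_{m_n}(\C)$, and let $x\in N$ be the element corresponding to $b\otimes1$ under the first $n$ splittings. Every $T_{n'}$ with $n'\ge n$ carries left and right multiplication by $b$ to left and right multiplication by $x$, and therefore so does $T$. Writing $A=\bigotimes_n(M_{m_n}(\C),\omega_{y_n})$, we conclude that
\[
TAT^*\subset N,\qquad TA'T^*\subset N'.
\]
Taking commutants in the second inclusion gives $N=TAT^*$. Since $N$ is of type III$_1$, Theorem \ref{thm:AW} shows that $N\cong R_\infty$.
\end{proof}

\end{document}
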